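\documentclass[11pt,a4paper]{article}
\usepackage[margin=3.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem*{cor*}{Corollary}
\swapnumbers
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{example}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\newcommand{\W}{\mathrm W}
\newcommand{\K}{\mathrm K}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ur}{\mathit{ur}}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\form}[1]{\langle #1\rangle}
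\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\parity}{par}

\begin{document}
\title{The failure of purity for the Witt ring of a scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
An unramified quadratic form over the function field of a smooth variety need
not be Witt equivalent to the generic fibre of a symmetric vector bundle. We
obtain counterexamples by deforming an exterior power of the standard
representation of an orthogonal group and twisting by torsors. They exist in
dimension five, the smallest dimension possible, and the obstruction can lie in
arbitrarily high codimension.
\end{abstract}

\tableofcontents

\section*{Introduction}
This article gives a negative answer to the purity question for Witt rings of
smooth varieties.

Let $X$ be a regular integral scheme on which two is invertible, with function
field $K$. We say that a class in $\W(K)$ \textbf{extends} to $X$ if it lies in
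the image of $\W(X)$. Such a class is \textbf{unramified}: it comes from the
local ring of every point of codimension one. The unramified classes form a
ring $\W_\ur(X)$, and \textbf{purity} is the assertion that
\[
  \W(X)\to\W_\ur(X)
\]
is surjective. The following is known.
\begin{itemize}
\item Purity holds in dimensions at most two \cite{CS}, three \cite{OPSS} and
  four \cite{BW}.
\item Purity holds for regular local rings containing a field \cite{OP}. An
  unramified class on a smooth variety therefore extends to a neighbourhood of
  every point.
\item Two related statements fail for smooth affine complex fivefolds: the
  injectivity of $\W(X)\to\W(K)$ \cite{Totaro}, and purity for the graded piece
  $\mathrm I^2/\mathrm I^3$ \cite{AW}. Neither failure provides an unramified
  Witt class that does not extend.
\end{itemize}
For the Witt ring itself, the question has to our knowledge remained open in
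every dimension above four. See \cite{Auel} for a survey.

Our starting point is the method by which Zibrowius \cite{Z} constructs the
$\lambda$-structure on the Grothendieck-Witt ring. One computes with exterior
powers of symmetric representations, and transports the result to symmetric
bundles by twisting with a torsor. We apply this to the form
\[
  \lambda^{2m}b(\alpha,\alpha')+u\wedge\alpha\wedge\alpha'
  \qquad\text{on }\Lambda^{2m}U,
\]
where $(U,b)$ is the standard representation of $\SO_{4m+1}$ and $u\in U$ is a
variable vector. It defines an unramified class on the complement of a quadric
in $\PP^{4m+1}$. This class extends when $b$ is split, but not after twisting by
a sufficiently general torsor.

The case $m=1$ leads to \textbf{Albert forms}, the six-dimensional quadratic
forms of determinant $-1$. Anisotropic Albert forms exist over many fields, for
instance over $\mathbb Q(t)$.

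\begin{mainthm}\label{thm:five}
Let $q$ be an anisotropic Albert form over a field $F$ of characteristic not two.
\begin{enumerate}
\item[(1)] Purity fails for the affine fivefold $X=\PP^5_F-\{q=0\}$. More
  precisely, some Witt class extends to the complement of a rational point of
  $X$, but not to $X$.
\item[(2)] Purity fails for the five-dimensional projective quadric defined by
  $q\perp\form{-a}$ over the rational function field $F(a)$.
\end{enumerate}
\end{mainthm}

Thus the dimension bound of Balmer and Walter is sharp. Spreading out gives
examples over smaller fields (Examples~\ref{eg:affine} and~\ref{eg:projective}):

\begin{cor*}
Over every field of characteristic not two, purity fails for a smooth rational
affine variety of dimension eight. It also fails for a smooth complex projective
variety of dimension nine.
\end{cor*}

We do not know the smallest dimension of a complex counterexample. One might
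hope to repair purity by testing at all points up to some fixed codimension.
The forms with larger $m$ show that this is impossible.

\begin{mainthm}\label{thm:codim}
Let $k$ be an algebraically closed field of characteristic not two, and let
$m\geq1$. There are a smooth $k$-variety $X$, a smooth closed subvariety $Z$ of
codimension $4m+1$ and a class in $\W(k(X))$ that extends to $X-Z$ but not
to~$X$.
\end{mainthm}

The two theorems use different obstructions. For Theorem~\ref{thm:codim}, an
extension would solve a system of equations between exterior powers in a
symmetric representation ring, and we show that this system has no solution.
For Theorem~\ref{thm:five}, the obstruction is the parity of an Euler
characteristic.

That parity was used by Eisenbud, Popescu and Walter to exhibit a symmetric
sheaf on $\PP^5$ without a symmetric resolution \cite[\S9]{EPW}. Our form for
$m=1$ is derived from their construction, in the case where their sextic
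degenerates to a triple quadric (cf.\ \cite{OGrady}). Witt groups of quadrics
themselves are studied in \cite{Xie}; we do not need those computations.

\section{Generalities}
All ambient schemes are regular, noetherian, separated, of finite dimension and
defined over $\ZZ[\frac12]$. For quadratic forms over fields we refer to
\cite{Lam}.

\subsection{Witt groups with support}
For a closed subset $Z\subset X$, let $\W^i_Z(X)$ denote Balmer's Witt groups of
complexes of vector bundles that are exact outside $Z$. They are four-periodic
in $i$, and $\W^0_X(X)=\W(X)$. We use four standard facts.

\begin{itemize}
\item[(W1)] For closed subsets $Z'\subset Z$ there is a long exact sequence
  \[
    \W^i_{Z'}(X)\to\W^i_Z(X)\to\W^i_{Z-Z'}(X-Z')
    \xrightarrow{\;\partial\;}\W^{i+1}_{Z'}(X)\to\cdots,
  \]
  compatible with enlarging supports and with restricting to open subsets. The
  group $\W^i_Z(X)$ depends only on an open neighbourhood of $Z$, and it is
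  additive for disjoint unions of supports \cite{Balmer1,Balmer2}.
\item[(W2)] For a regular local ring of dimension $c$, the Witt groups with
  support in the closed point vanish in degrees $i\not\equiv c\bmod 4$
  \cite[\S6]{BW}.
\item[(W3)] Let $D\subset X$ be a regular divisor, with normal bundle
  $N=\cO(D)/\cO$. Viewing a vector bundle on $D$ as a sheaf on $X$ gives an
  isomorphism $\W(D,N)\cong\W^1_D(X)$, compatible with restricting to open
  subsets \cite{Gille2}. Here $\W(D,N)$ is the Witt group of $N$-valued
  symmetric forms.
\item[(W4)] Let $\cF$ be a vector bundle on $X$ with a symmetric form that is
  non-degenerate outside $D$, and let $\cF^\#\supset\cF$ be the dual lattice.
  Suppose that $\cF^\#/\cF$ is a vector bundle on $D$. Then
  $\partial(\cF|_{X-D})$ is the class of $\cF^\#/\cF$ with its induced
  $N$-valued form.
\end{itemize}
The last fact is the definition of $\partial$ by the cone of $\cF\to\cF^\vee$,
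given a suitable choice of sign in (W3). At a generic point of $D$, it recovers
the classical second residue map.

\begin{lem}\label{lem:support}
Let $Z\subset X$ have codimension at least $c$, and let $y\in\W^i_Z(X)$. Suppose
that the germ of $y$ vanishes at each point of $Z$ of codimension $c$ in $X$.
Then $y$ comes from $\W^i_{Z'}(X)$ for some $Z'\subset Z$ of codimension at
least $c+1$. The hypothesis is automatic if $i\not\equiv c\bmod4$.
\end{lem}
\begin{proof}
There are finitely many points in question, and all are generic points of $Z$.
Choose neighbourhoods of them on which $y$ vanishes and whose intersections with
$Z$ are pairwise disjoint. Let $Z'$ be the part of $Z$ outside these
neighbourhoods, and apply (W1). The last sentence is (W2).
\end{proof}

\begin{lem}\label{lem:residue}
Let $X$ be integral, and let $D$ be an integral regular divisor cut out by a
global function $\varpi$. If a Witt class $y$ extends to $X-D$, then its first
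and second residues with respect to $\varpi$ extend to $D$.
\end{lem}
\begin{proof}
The function $\varpi$ trivializes $N$, so (W3) turns $\partial$ into a map
$\W(X-D)\to\W(D)$. This provides the extension of the second residue. The first
residue of $y$ is the second residue of $\form\varpi y$.
\end{proof}

\subsection{Twisting by torsors}\label{sec:twisting}
An \'etale $G$-torsor over a scheme $S$ turns symmetric representations of $G$
into symmetric bundles on $S$. This construction commutes with sums, tensor
products and exterior powers, so it defines a $\lambda$-morphism
\[
  \GW(\mathrm{Rep}\,G)\to\GW(S);
\]
see \cite[\S2.2]{Z}. For $G=\SO_n$, the twists of the standard representation
are the triples $(\cU,b,\tau)$ in which $(\cU,b)$ is a symmetric bundle of rank
$n$ and $\tau\colon\lambda^n(\cU,b)\cong\form1$ is an isometry. \'Etale locally,
such a triple has an orthonormal basis $e_1,\dots,e_n$ with
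$\tau(e_1\wedge\dots\wedge e_n)=1$. Identities between tensors built from $b$
and $\tau$ may therefore be checked on the standard representation.

\section{A deformed exterior power}\label{sec:form}
Fix $m\geq1$, and put $n:=4m+1$ and $d:=\frac12\binom{4m}{2m}$. Let $S$ be
integral, and let $(\cU,b,\tau)$ be the triple associated with an
$\SO_n$-torsor over $S$. Write $[s:u]$ for the points of the bundle of lines
$P:=\PP(\cO\oplus\cU)$, and put
\[
  q(s,u):=s^2-b(u,u).
\]
We will use the following subschemes of $P$:
\[
  Q:=\{q=0\},\qquad H:=\{s=0\}=\PP(\cU),\qquad
  X:=P-Q,\qquad X^\circ:=X-H.
\]
So $X$ is the scheme of non-degenerate lines that appears in \cite[\S3]{Z}. On
$X$, the form $q$ makes $\cO(-1)$ a symmetric line bundle.

\begin{defn}\label{def:beta}
Let $\cE$ be the pullback of $\Lambda^{2m}\cU$ to $P$. We define a symmetric
form on $\cE$, with a simple pole along $H$, by
\[
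  \beta(\alpha,\alpha'):=\lambda^{2m}b(\alpha,\alpha')
  +\frac{\tau(u\wedge\alpha\wedge\alpha')}{s}.
\]
\end{defn}

\begin{lem}\label{lem:det}
We have $\det\beta=(q/s^2)^d\cdot\det\lambda^{2m}b$.
\end{lem}
\begin{proof}
It suffices to treat the standard representation. There the claim is an
identity with integer coefficients, which we may check over $\mathbb C$ with
$s=1$. By $\SO_n$-invariance and density, we may assume that $u=re_n$.

Let $e_I$ be the usual basis of $\Lambda^{2m}U$. The vectors $e_I$ with $n\in I$
split off as an orthonormal family. The others form $d$ mutually orthogonal
pairs $e_I,e_J$ with $I\sqcup J=\{1,\dots,4m\}$. Each pair has Gram matrix
$\left(\begin{smallmatrix}1&\pm r\\ \pm r&1\end{smallmatrix}\right)$, so the
determinant is $(1-r^2)^d$.
\end{proof}

In particular, $(\cE,\beta)$ is a symmetric bundle over $X^\circ$. We write
$x^\circ\in\W(X^\circ)$ for its class, and $x$ for the class of its generic
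fibre. All our counterexamples are derived from $x$.

To describe the behaviour along $H$, let $\cT:=\cU/\cO(-1)$ be the tautological
quotient bundle on $H$. It has rank $4m$, and $\tau$ identifies its determinant
with the normal bundle $\cO_H(1)$. The wedge product is thus a non-degenerate
symmetric $\cO_H(1)$-valued form on $\cN:=\Lambda^{2m}\cT$. Denote its class by
\[
  \nu\in\W(H,\cO(1))\cong\W^1_H(P).
\]

\begin{prop}\label{prop:boundary}\hfill
\begin{enumerate}
\item[(1)] In $\W^1_{H\cap X}(X)$ we have $\partial x^\circ=\nu|_X$.
\item[(2)] If $\cL\subset\cU$ is a line subbundle, then $x$ extends to the
  complement in $X$ of the section $\PP(\cL)\subset H$.
\item[(3)] The class $x$ is unramified on $X$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The polar part of $\beta$ is a form on $\cE$ with values in $\cO(H)/\cO$.
By Definition~\ref{def:beta}, it is the pullback of the wedge product along the
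surjection $\cE\to\cN$. Let $\cF$ be the kernel of this surjection. It is a
vector bundle on $P$, and $\beta(\cF,\cE)\subset\cO$.

As $\cN$ has rank $2d$, the determinant of $\cF\hookrightarrow\cE$ has divisor
$2dH$. By Lemma~\ref{lem:det}, the determinant of $\beta\colon\cF\to\cE^\vee$
has divisor
\[
  2dH+(dQ-2dH)=dQ.
\]
So over $X$ we have $\cF^\#=\cE$ and $\cF^\#/\cF=\cN$. Now apply (W4).

(2) Over $H-\PP(\cL)$, the bundle $\cL$ is a subbundle of $\cT$. The associated
filtration of the exterior power is an exact sequence
\[
  0\to\cL\otimes\Lambda^{2m-1}(\cT/\cL)\to\cN\to\Lambda^{2m}(\cT/\cL)\to0.
\]
The outer terms have equal rank, and the wedge product vanishes on the first.
So the first term is a Lagrangian, and $\nu$ vanishes outside $\PP(\cL)$. The
claim follows from (1) and (W1).

(3) The only point of codimension one in $X$ outside $X^\circ$ is the generic
point of $H$. It lies over the generic point of $S$, where (2) applies.
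\end{proof}

\begin{rem}
If $\cL$ is isotropic, then $\PP(\cL)$ lies in $Q$, and $x$ extends to all of
$X$. So the twisting is essential.
\end{rem}

\section{No purity in dimension five}\label{sec:five}
In this section, $m=1$ and $S=\Spec F$. Any Albert form is similar to
$\form1\perp-b$ for a five-dimensional form $b$ of determinant one. Rescaling
$q$ does not change the affine variety in Theorem~\ref{thm:five}, and for the
quadric it amounts to rescaling the variable $a$. We may therefore assume that
$q$ is the form of Section~\ref{sec:form}.

\subsection{A parity invariant}
For a symmetric complex $M$ representing a class in $\W^1(P)$, put
\[
  \parity(M):=\chi(P,M(-3))\bmod2.
\]
This depends only on the Witt class. Indeed, a neutral $M$ fits into a triangle
$L\to M\to L^\vee[1]$. The canonical bundle of $P=\PP^5$ is $\cO(-6)$, so Serre
duality gives $\chi(L^\vee(-3))=-\chi(L(-3))$, and $\chi(M(-3))$ is even. By
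forgetting supports, we obtain compatible homomorphisms
$\parity\colon\W^1_Z(P)\to\ZZ/2$ for all closed $Z$.

\begin{lem}\label{lem:parity}\hfill
\begin{enumerate}
\item[(1)] We have $\parity(\nu)=1$.
\item[(2)] Suppose that $q$ is anisotropic, and that $Z\subset Q$ has
  codimension at least two in $P$. Then $\parity$ vanishes on $\W^1_Z(P)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) On $H=\PP^4$ we have $\cT\cong T_H(-1)$ and
$\Lambda^2T_H\cong\Omega^2_H(5)$. Hence $\cN(-3)\cong\Omega^2_H$, which has
Euler characteristic one.

(2) Apply Lemma~\ref{lem:support} with $c=2,3,4$. It shows that every class
comes from a complex supported at finitely many closed points of $Q$. The Euler
characteristic of such a complex is an integral linear combination of the
degrees of these points. By Springer's theorem on extensions of odd degree, all
these degrees are even.
\end{proof}

\subsection{The complement of an Albert quadric}
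Together with Proposition~\ref{prop:boundary}, the next result proves
Theorem~\ref{thm:five}(1).

\begin{prop}\label{prop:affine}
If $q$ is anisotropic, then $x$ does not extend to $X$.
\end{prop}
\begin{proof}
Suppose that $y\in\W(X)$ has generic fibre $x$. We deduce in three steps that
$\parity(\nu)=0$.

\medskip\noindent\textbf{Step 1.}
The class $w:=x^\circ-y|_{X^\circ}$ vanishes at the generic point. By
Lemma~\ref{lem:support} with $c=0,1,2,3$, it comes from a class
$\tilde w\in\W^0_{C^\circ}(X^\circ)$ with $\dim C^\circ\leq1$. Let $C$ be the
closure of $C^\circ$ in $P$. Then $\Sigma:=C-C^\circ$ is a finite subset of
$Q\cup H$. By (W1), we may view $\tilde w$ as an element of
$\W^0_{C-\Sigma}(P-\Sigma)$. Write its boundary as
\[
  \partial\tilde w=z_Q+z_H\in\W^1_{\Sigma\cap Q}(P)\oplus\W^1_{\Sigma-Q}(P).
\]

\medskip\noindent\textbf{Step 2.}
By exactness, $\partial\tilde w$ maps to zero in $\W^1_C(P)$, so its parity is
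zero. Lemma~\ref{lem:parity}(2) gives $\parity(z_Q)=0$. Hence $\parity(z_H)=0$.

\medskip\noindent\textbf{Step 3.}
The support of $z_H$ is contained in $H\cap X$. By the naturality of $\partial$
and Proposition~\ref{prop:boundary}(1),
\[
  z_H|_X=\partial w=\partial x^\circ=\nu|_X
  \qquad\text{in }\W^1_{H\cap X}(X).
\]
The middle equality holds because $y$ is defined on all of $X$. By (W1), the
difference $\nu-z_H\in\W^1_H(P)$ therefore comes from $\W^1_{H\cap Q}(P)$. As
$H\cap Q$ has codimension two, Lemma~\ref{lem:parity}(2) gives
\[
  \parity(\nu)=\parity(z_H)=0.
\]
This contradicts Lemma~\ref{lem:parity}(1).
\end{proof}

\subsection{A projective quadric}
Let $Y$ be the quadric $q(s,u)=az^2$ over $F(a)$. Forgetting the coordinate $z$
defines a double cover $f\colon Y\to P_{F(a)}$, branched along $Q$. The
following is Theorem~\ref{thm:five}(2).

\begin{prop}\label{prop:quadric}
The class $f^*x$ is unramified on $Y$. If $q$ is anisotropic, it does not extend
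to $Y$.
\end{prop}
\begin{proof}
Over $X$, the class is unramified by Proposition~\ref{prop:boundary}(3). Along
$Q$, the ramification index of $f$ is two. All entries of a diagonalization of
$x$ thus acquire even valuation, and $f^*x$ is unramified there too.

Suppose that $f^*x$ extends to $Y$. Restrict an extension to $f^{-1}(X)$, which
is finite \'etale over $X_{F(a)}$, and push it forward using the trace. The
extension of function fields is generated by $\sqrt{ag}$, where $g:=q/s^2$. By
the projection formula, we find that
\[
  \form{2,2ag}\cdot x
\]
extends to $X_{F(a)}$. Apply Lemma~\ref{lem:residue} to
$X\times_F\Spec F[a]_{(a)}$ with $\varpi=a$. It shows that the second residue
$\form{2g}x$ extends to $X$. The class $\form g$ also extends, since it is the
generic fibre of $(\cO(-1),q)$. So $x$ extends, contrary to
Proposition~\ref{prop:affine}.
\end{proof}

\section{Obstructions in high codimension}
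Now let $m$ be arbitrary, and let $k$ be algebraically closed. We twist by a
torsor under the diagonal subgroup $\Gamma\subset\SO_n$. Its standard
representation splits into symmetric lines,
\[
  U=\chi_1+\dots+\chi_n,\qquad\chi_1\cdots\chi_n=1,
\]
and $\chi_1,\dots,\chi_{4m}$ identify $\Gamma$ with $\{\pm1\}^{4m}$. Let $R$ be
the representation ring of $\Gamma$, reduced modulo two. The products
$\chi_I:=\prod_{i\in I}\chi_i$ form a basis of $R$, where $I$ runs over the
subsets of $\{1,\dots,n\}$ up to complement.

\subsection{The base}
Put $M:=(\mathbb A^3-0)/\{\pm1\}$ and $S:=M^{4m}$. Twisting by the
$\Gamma$-torsor $(\mathbb A^3-0)^{4m}\to S$ defines a homomorphism
$R\to\W(S)$, because $\form{1,1}$ is hyperbolic over $k$.

\begin{lem}\label{lem:base}
Twisting and forgetting the form induce isomorphisms
\[
  R\xrightarrow{\;\cong\;}\W(S)\xrightarrow{\;\cong\;}\K(S)/2,
\]
and the map $\W(S)\to\W(k(S))$ is injective.
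\end{lem}
\begin{proof}
The variety $M$ is the complement of the zero section in the total space of
$\cO(-2)$ over $\PP^2$. The twist $\chi$ of the sign character is $\cO(1)$,
equipped with the tautological form $\cO(2)\to\cO$. This form vanishes to first
order along the zero section.

Let $T$ be a smooth variety. Then $\W(\PP^2\times T)=\W(T)$ \cite{Nenashev}.
Combining this with homotopy invariance \cite{Gille1}, (W1) and (W3), we obtain
an exact sequence
\[
  \W(T)\to\W(M\times T)\xrightarrow{\;\partial\;}
  \W(\PP^2\times T,\cO(-2))\cong\W(T).
\]
The last isomorphism is given by tensoring with $\cO(1)$. By (W4),
$\partial(\chi\alpha)=\alpha$ for all $\alpha\in\W(T)$. So $\W(M\times T)$ is
generated over $\W(T)$ by $1$ and $\chi$. By induction, $R\to\W(S)$ is
surjective.

The corresponding sequence in K-theory gives
\[
  \K(M\times T)=\K(T)[\chi]\big/\big(\chi^2-1,\,(1-\chi)^3\big).
\]
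The second relation reads $4(1-\chi)=0$, so it disappears modulo two. Hence
$R\to\K(S)/2$ is an isomorphism. Moreover, duality acts trivially on $\K(S)$,
so metabolic bundles have classes in $2\K(S)$. The forgetful map is therefore
well-defined, and both displayed maps are isomorphisms.

Finally, $k(S)$ is a rational function field, over which
$\chi_1,\dots,\chi_{4m}$ become $\form{t_1},\dots,\form{t_{4m}}$ for $4m$ of the
variables. A sum of distinct square-free monomials in these is anisotropic.
This proves the injectivity.
\end{proof}

\subsection{The obstruction}
Apply Section~\ref{sec:form} to the twist $\cU=\cL_1\perp\dots\perp\cL_n$ of $U$
over $S$. By Proposition~\ref{prop:boundary}(2), the class $x$ extends outside
$Z:=\PP(\cL_1)\subset X$, a smooth subvariety of codimension $n$.
Theorem~\ref{thm:codim} thus reduces to the following statement.

\begin{prop}
The class $x$ does not extend to $X$.
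\end{prop}
\begin{proof}
Suppose that $\cG$ is a symmetric bundle on $X$ with generic Witt class $x$.
The projection $X\to S$ has sections $p_0:=\PP(\cO)$ and $p_i:=\PP(\cL_i)$ for
$1\leq i\leq n$. Let $y_i\in R$ be the class of $p_i^*\cG$. By
Lemma~\ref{lem:base}, we can compute $y_i$ either in $\W(k(S))$ or in
$\K(S)/2$. We do both and compare.

\medskip\noindent\textbf{Step 1: Witt classes.}
A Witt class over a regular local ring that vanishes over the field of fractions
also vanishes over the residue field. This is standard for discrete valuation
rings, and the general case follows by induction along a regular system of
parameters. So $\cG$ and $\beta$ are Witt equivalent at every point of
$X^\circ$. In particular,
\[
  y_0=\lambda^{2m}U=\sum_{|I|=2m}\chi_I.
\]

To find $y_i$, work over $k(S)$ with generators $e_j$ of the $\cL_j$. Restrict
$\beta$ to the line $[1:re_i]$, whose point at infinity is $p_i$. As in
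Lemma~\ref{lem:det}, the vectors $e_I$ with $i\in I$ split off unchanged. The
others form planes with Gram matrices
\[
  \begin{pmatrix}b_I&cr\\ cr&b_J\end{pmatrix},
  \qquad b_I,b_J,c\in k(S)^\times.
\]
Since $c^2r^2-b_Ib_J$ is a square in $k(S)((r^{-1}))$, these planes are
hyperbolic over the completion at $p_i$. Hence $y_i$ is the sum of the $\chi_I$
with $|I|=2m$ and $i\in I$. Therefore
\begin{equation}\label{eq:witt}
  y_0-y_i=\lambda^{2m}(U-\chi_i)\qquad(1\leq i\leq n).
\end{equation}

\medskip\noindent\textbf{Step 2: K-theory classes.}
The restriction $\K(P)\to\K(X)$ is surjective, and $\cO(-2)$ is trivial on $X$.
So $[\cG]=\alpha+\delta\cdot[\cO(-1)]$ for some $\alpha,\delta\in\K(S)$. The
bundle $\cO(-1)$ restricts to $\cO$ along $p_0$ and to $\cL_i$ along $p_i$.
Comparing with \eqref{eq:witt}, we obtain an element $\delta\in R$ with
\begin{equation}\label{eq:system}
  (1-\chi_i)\,\delta=\lambda^{2m}(U-\chi_i)\qquad(1\leq i\leq n).
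\end{equation}

\medskip\noindent\textbf{Step 3: The system has no solution.}
Let $\delta_I\in\ZZ/2$ be the coefficient of $\chi_I$ in $\delta$. For
$i\notin I$, comparing coefficients of $\chi_I$ in \eqref{eq:system} gives
\[
  \delta_I+\delta_{I\cup\{i\}}=
  \begin{cases}1&\text{if }|I|=2m,\\0&\text{otherwise.}\end{cases}
\]
Add these equations along the chain
$\emptyset\subset\{1\}\subset\dots\subset\{1,\dots,n\}$. The result is
$\delta_\emptyset+\delta_{\{1,\dots,n\}}=1$. But both summands are the
coefficient of the trivial character, so their sum is zero.
\end{proof}

\section{Examples}
We return to $m=1$ and make specific choices of the torsor. The verifications
are collected after the statements.

\begin{example}[affine varieties]\label{eg:affine}
Let $k$ be any field of characteristic not two. Put
\begin{equation}\label{eq:b}
  b:=\form{\,t_1(1+t_1),\;t_2,\;-t_1t_2,\;t_3,\;-(1+t_1)t_3\,},
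\end{equation}
and let $S\subset\mathbb A^3_k$ be the open subset on which these entries are
invertible. Then purity fails for the affine eightfold $X\subset\PP^5\times S$.

Over $\mathbb R$ we may instead use $b=\form{-1,-1,-t_1,-t_2,t_1t_2}$, and over
$\mathbb Q$ we may use $b=\form{-1,-1,-2,-t,2t}$. These give counterexamples of
dimensions seven and six.
\end{example}

\begin{example}[a complex projective variety]\label{eg:projective}
Let $g$ run over the five functions $t_1$, $1+t_1$, $t_2$, $t_3$, $t_4$. Let $E$
be the field obtained from $\mathbb C(t_1,\dots,t_4)$ by adjoining square roots
of
\[
  h_g:=g(g+3)(1+3g),
\]
and let $S$ be a smooth projective model of $E$. With $b$ as in \eqref{eq:b},
the quadric $q=t_4z^2$ over $E$ extends to a smooth quadric bundle $Y\to S$.
Purity fails for the projective ninefold $Y$.
\end{example}

\begin{example}[the $\gamma$-filtration]\label{eg:gamma}
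For a smooth variety over an infinite field, the global sections of the $j$-th
step of the sheafified $\gamma$-filtration are $\W_\ur(X)\cap\mathrm I^j(K)$
\cite[\S4.3]{Z}. For every $j$, there is a smooth affine fivefold on which one
of these sections does not come from $\W(X)$.
\end{example}

\begin{proof}[Calculations for Example~\ref{eg:affine}]
In each case, $\det b$ is the square of a unit, so $b$ comes from an
$\SO_5$-torsor. The class $x$ is unramified by
Proposition~\ref{prop:boundary}(3). By Proposition~\ref{prop:affine}, it does
not even extend to the generic fibre of $X\to S$, provided that $q$ is
anisotropic over $k(S)$.

For \eqref{eq:b}, we have
\[
  q=\form{1,-t_1(1+t_1)}\perp-t_2\form{1,-t_1}\perp-t_3\form{1,-(1+t_1)}.
\]
The three binary forms are anisotropic over $k(t_1)$, so $q$ is anisotropic over
$k(t_1)((t_2))((t_3))$. In the other two cases, $q$ is
$\form{1,1,1,t_1}\perp t_2\form{1,-t_1}$ or $\form{1,1,1,2}\perp t\form{1,-2}$,
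and the same argument applies.
\end{proof}

\begin{proof}[Calculations for Example~\ref{eg:projective}]
The use of degenerating elliptic curves to remove ramification follows Gabber's
appendix to \cite{CT}.

Let $v$ be a discrete valuation of $E$ that is trivial on $\mathbb C$. If
$v(g)>0$, then $v(h_g)=v(g)$. If $v(g)<0$, then $v(h_g)=3v(g)$. As $h_g$ is a
square, $v(g)$ is always even. So each $\form g$ extends to a symmetric line
bundle on $S$. In particular, $b$ extends to a triple $(\cU,b,\tau)$ over $S$,
and we obtain the smooth quadric bundle $Y$ with its double cover
$f\colon Y\to P$.

The class $f^*x$ is unramified on $Y$. As in Proposition~\ref{prop:quadric},
this is because $x$ is unramified on $X$ and $f$ has ramification index two
along $Q$.

Suppose that $f^*x$ extends to $Y$. Then it extends to the quadric $q=t_4z^2$
over $E$, and hence over
\[
  E_0:=k_0(t_1,\dots,t_4)\big(\sqrt{h_g}\big)_g
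\]
for some finitely generated subfield $k_0\subset\mathbb C$. Choose a discrete
valuation of $k_0$ extending the $3$-adic valuation of $\mathbb Q$, with residue
field $\kappa$. Its Gauss extension to $k_0(t_1,\dots,t_4)$ has residue field
$\kappa(t_1,\dots,t_4)$. Each $h_g$ reduces to $g^2$, and is therefore a square
in the completion. So the valuation extends to $E_0$ without changing the
residue field.

The functions $g$ are units for this valuation. Thus the quadric has a smooth
model over the valuation ring, and $\beta$ is defined on this model. By
Lemma~\ref{lem:residue}, the first residue of $f^*x$ extends to the special
fibre. This residue is the class $f^*x$ on the quadric $q=t_4z^2$ over
$\kappa(t_1,\dots,t_4)$. This contradicts Proposition~\ref{prop:quadric} with
$F=\kappa(t_1,t_2,t_3)$ and $a=t_4$.
\end{proof}

\begin{proof}[Calculations for Example~\ref{eg:gamma}]
Take $X$ and $x$ as in Proposition~\ref{prop:affine}, and extend scalars to the
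rational function field $F(a_1,\dots,a_j)$. The class
\[
  (\form{a_1}-1)\cdots(\form{a_j}-1)\cdot x
\]
is unramified and lies in $\mathrm I^j$. Its iterated second residue with
respect to $a_j,\dots,a_1$ is $x$. If it extended, then so would $x$, by
Lemma~\ref{lem:residue}.
\end{proof}

\begin{thebibliography}{OPSS99}
\bibitem[AW15]{AW} B.~Antieau and B.~Williams, \emph{Topology and purity for
  torsors}, Doc. Math. \textbf{20} (2015).
\bibitem[Aue12]{Auel} A.~Auel, \emph{Remarks on the Milnor conjecture over
  schemes}, Adv. Stud. Pure Math. \textbf{63} (2012).
\bibitem[Bal00]{Balmer1} P.~Balmer, \emph{Triangular Witt groups I, II},
  K-Theory \textbf{19} (2000) and Math. Z. \textbf{236} (2001).
\bibitem[Bal01]{Balmer2} P.~Balmer, \emph{Witt cohomology, Mayer-Vietoris,
  homotopy invariance and the Gersten conjecture}, K-Theory \textbf{23} (2001).
\bibitem[BW02]{BW} P.~Balmer and C.~Walter, \emph{A Gersten-Witt spectral
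  sequence for regular schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35}
  (2002).
\bibitem[CT02]{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Exposant et indice
  d'alg\`ebres simples centrales non ramifi\'ees}, with an appendix by
  O.~Gabber, Enseign. Math. \textbf{48} (2002).
\bibitem[CTS79]{CS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{Fibr\'es
  quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244}
  (1979).
\bibitem[EPW01]{EPW} D.~Eisenbud, S.~Popescu and C.~Walter, \emph{Lagrangian
  subbundles and codimension 3 subcanonical subschemes}, Duke Math. J.
  \textbf{107} (2001).
\bibitem[Gil03]{Gille1} S.~Gille, \emph{Homotopy invariance of coherent Witt
  groups}, Math. Z. \textbf{244} (2003).
\bibitem[Gil07]{Gille2} S.~Gille, \emph{A general d\'evissage theorem for Witt
  groups}, Arch. Math. \textbf{88} (2007).
\bibitem[Lam05]{Lam} T.~Y.~Lam, \emph{Introduction to quadratic forms over
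  fields}, Grad. Stud. Math. \textbf{67}, Amer. Math. Soc., 2005.
\bibitem[Nen09]{Nenashev} A.~Nenashev, \emph{On the Witt groups of projective
  bundles and split quadrics: geometric reasoning}, J. K-Theory \textbf{3}
  (2009).
\bibitem[O'G12]{OGrady} K.~G.~O'Grady, \emph{EPW-sextics: taxonomy},
  Manuscripta Math. \textbf{138} (2012).
\bibitem[OP99]{OP} M.~Ojanguren and I.~Panin, \emph{A purity theorem for the
  Witt group}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{32} (1999).
\bibitem[OPSS99]{OPSS} M.~Ojanguren, R.~Parimala, R.~Sridharan and V.~Suresh,
  \emph{Witt groups of the punctured spectrum of a 3-dimensional regular local
  ring and a purity theorem}, J. London Math. Soc. (2) \textbf{59} (1999).
\bibitem[Tot03]{Totaro} B.~Totaro, \emph{Non-injectivity of the map from the
  Witt group of a variety to the Witt group of its function field}, J. Inst.
  Math. Jussieu \textbf{2} (2003).
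\bibitem[Xie19]{Xie} H.~Xie, \emph{Witt groups of smooth projective quadrics},
  Adv. Math. \textbf{346} (2019).
\bibitem[Zib14]{Z} M.~Zibrowius, \emph{The $\gamma$-filtration on the Witt ring
  of a scheme}, arXiv preprint, November 2014.
\end{thebibliography}
\end{document}
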